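\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\te}{\tilde{e}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\vu}{\vec{u}}
\newcommand{\uL}{\underline{L}}
\newcommand{\nat}{\nabla_{\!\mathrm{tan}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hdot}{\dot{H}^1}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}

\title[Rigidity for focusing wave equations]{Rigidity of solutions of the focusing wave equation with the compactness property}
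\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimensions $3$, $4$ and $5$, a nonzero solution of the focusing energy-critical wave equation with the compactness property is a solitary wave. This is the rigidity conjecture of Duyckaerts, Kenig and Merle, previously known only in dimension $3$. We deduce it from a Liouville theorem that does not assume compactness: a bounded global solution whose energy concentrates in $|x|=o(|t|)$ in both time directions is stationary.
\end{abstract}

\maketitle

\section{Introduction}
Let $N\in\{3,4,5\}$ and $p=\frac{N+2}{N-2}$. This article is about real-valued solutions of
\begin{equation}
\label{CP}
\left\{\begin{aligned}
\partial_t^2u-\Delta u&=|u|^{p-1}u,\quad x\in\RR^N\\
\vu(0)&\in\HH=\hdot(\RR^N)\times L^2(\RR^N),
\end{aligned}\right.
\end{equation}
where $\vu=(u,\partial_tu)$. Solutions are continuous in $\HH$, belong to $L^p_tL^{2p}_x$ locally in time, and satisfy Duhamel's formula. They conserve the energy and the momentum
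$$E=\int\frac12|\nabla_{t,x}u|^2-G(u)\,dx,\qquad P=\int\partial_tu\nabla u\,dx,\qquad\text{where }G(u)=\frac{|u|^{p+1}}{p+1}.$$
A solution with maximal interval of existence $I$ has \emph{the compactness property} if, for some functions $\lambda:I\to(0,\infty)$ and $x:I\to\RR^N$, the set
\begin{equation}
\label{defK}
K=\left\{\Big(\lambda(t)^{\frac{N-2}{2}}u\big(t,\lambda(t)\cdot+x(t)\big),\lambda(t)^{\frac N2}\partial_tu\big(t,\lambda(t)\cdot+x(t)\big)\Big)\;:\;t\in I\right\}
\end{equation}
has compact closure in $\HH$. Such solutions appear as weak limits of any bounded solution that does not scatter \cite{DKM15}.

The known examples are the solitary waves. Let $\Sigma$ be the set of nonzero $Q\in\hdot$ with $-\Delta Q=|Q|^{p-1}Q$. For $\ell\in\RR^N$ with $|\ell|<1$, the Lorentz transform of a function $u$ on $\RR^{1+N}$ is
$$u_\ell(t,x)=u\left(\frac{t-\ell\cdot x}{\sqrt{1-|\ell|^2}},\;x+\Big(\frac{1}{\sqrt{1-|\ell|^2}}-1\Big)\frac{\ell\cdot x}{|\ell|^2}\,\ell-\frac{t\ell}{\sqrt{1-|\ell|^2}}\right).$$
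If $Q\in\Sigma$, then $Q_\ell$ is a solution that travels with velocity $\ell$. Duyckaerts, Kenig and Merle conjectured in \cite{DKM16a} that no other nonzero solution has the compactness property.

They proved this for radial solutions in \cite{DKM11}. In \cite{DKM16a} they proved it without symmetry, assuming that a stationary solution obtained as a limit of $u$ is nondegenerate. For general solutions, after self-similar blow-up had been excluded by Kenig and Merle \cite{KM08}, they showed in \cite{DKM16b} that the compactness property implies $I=\RR$. Lei, Ren and Yang \cite{LRY} gave another proof of this fact and treated compactly supported perturbations of solitary waves for $N=3,4$. Very recently, Chen, Holmer and Shen \cite[Corollary 1.6]{CHS} proved the conjecture for $N=3$. To our knowledge it was open for $N=4$ and $N=5$.

Our main result strengthens the global existence theorem of \cite{DKM16b} to the full conjecture.

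\begin{theo}
\label{T:main}
Let $N\in\{3,4,5\}$, and let $u$ be a nonzero solution of \eqref{CP} with the compactness property. Then $u=Q_\ell$ for some $Q\in\Sigma$, with $\ell=-P/E$ and $|\ell|<1$.
\end{theo}

Compactness is used only to reduce Theorem \ref{T:main} to the next statement. We write
$$\|(v_0,v_1)\|_{\HH(R)}^2=\int_{|x|>R}|\nabla v_0|^2+v_1^2\,dx.$$

\begin{theo}
\label{T:Liouville}
Let $N\in\{3,4,5\}$, and let $u$ be a solution of \eqref{CP}, defined on $\RR$ and bounded in $\HH$, such that
\begin{equation}
\label{H}
\forall\eps>0,\quad\lim_{t\to\pm\infty}\|\vu(t)\|_{\HH(\eps|t|)}=0.
\end{equation}
Then $u$ is independent of time.
\end{theo}

In particular, a nonstationary solution cannot be asymptotic, at both ends of the time axis, to a sum of rescaled and translated elements of $\Sigma$ with scales and centers $o(|t|)$. The number of bubbles is arbitrary, and no symmetry or nondegeneracy is needed. Theorem \ref{T:Liouville} does not cover multi-solitons with distinct velocities. The argument of \cite{CHS} also uses both ends of the time axis. Our proof does not rely on it and includes $N=3$, but we claim priority only for $N=4,5$.

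The proof has two parts. We first show that the energy of $\vu(0)$ outside the ball of radius $R$ is $O(1/R)$. We then use the self-similar Lyapunov functional in a forward cone and in a backward cone, with vertices at distance of order $T$. When the two resulting inequalities are added, the terms that are odd under time reversal cancel, and what remains is $O(1/T)$. This gives $\partial_tu\in L^2(\RR^{1+N})$, and a virial identity then gives $\partial_tu=0$.

Section \ref{S:main} contains the proofs of the two theorems, except for the decay of the initial data, which is proved in Section \ref{S:decay}. A product estimate needed for $N=4$ is proved in the appendix.

Throughout, $r=|x|$, $\omega=x/r$, $\nat=r^{-1}\nabla_\omega$, and $\Lambda=x\cdot\nabla+\frac{N-2}{2}$. We set $S=L^p_tL^{2p}_x$ and $\|u\|_{S(A)}=\|\one_Au\|_S$ for $A\subset\RR^{1+N}$. We fix an even smooth function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

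\section{Rigidity}
\label{S:main}
We use three standard facts. First, for $v\in\hdot$ and $R>0$, the Hardy, Sobolev and trace inequalities give
\begin{equation}
\label{ext}
\|v/r\|_{L^2(r>R)}+\|v\|_{L^{p+1}(r>R)}+\|v\|_{L^{\frac{2(N-1)}{N-2}}(r=R)}\lesssim\|\nabla v\|_{L^2(r>R)}.
\end{equation}
The restriction of $v$ to $\{r>R\}$ also has an extension whose $\hdot$ norm is bounded by a constant times the right-hand side.

Second, the Gagliardo--Nirenberg inequality on the sphere and \eqref{ext} give, for almost every $R$,
\begin{equation}
\label{GN}
\int_{r=R}|v|^{p+1}\lesssim\|\nabla v\|_{L^2(r>R)}^{p-1}\int_{r=R}|\nat v|^2+\frac{v^2}{r^2}.
\end{equation}

Third, let $u$ be a global solution with $\|\vu(t_0)\|_{\HH(R)}\le\delta$, where $\delta$ is small. By the small data theory and finite speed of propagation (see \cite{KM08}), there is a global solution $\tilde u$ such that
\begin{equation}
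\label{small}
u=\tilde u\text{ on }\{r>R+|t-t_0|\},\qquad\sup_t\|(\tilde u,\partial_t\tilde u)(t)\|_{\HH}+\|\tilde u\|_S\lesssim\delta.
\end{equation}

All multipliers used below are smooth and compactly supported in space. Since $|u|^{p-1}u\in L^1_{\rm loc}L^2$, the corresponding identities are justified by regularization. In this section, constants may depend on $u$.

Theorem \ref{T:Liouville} follows from two propositions. The first is proved in Section \ref{S:decay} and the second in Subsection \ref{SS:SS}.

\begin{prop}
\label{P:decay}
Let $u$ be a global solution of \eqref{CP} satisfying \eqref{H}. Then
\begin{equation}
\label{decay}
\forall R>0,\quad\|\vu(0)\|_{\HH(R)}^2\le\frac CR.
\end{equation}
\end{prop}

\begin{prop}
\label{P:bulk}
Let $u$ be a bounded global solution of \eqref{CP} satisfying \eqref{H} and \eqref{decay}. Then, for all large $T$,
\begin{equation}
\label{bulk}
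\int_{-T}^T\int_{r\le T}(\partial_tu)^2+\frac{(\Lambda u)^2}{T^2}\,dx\,dt\le C,
\end{equation}
with $C$ independent of $T$.
\end{prop}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{T:Liouville}]
By the two propositions, \eqref{decay} and \eqref{bulk} hold. In particular $\partial_tu\in L^2(\RR^{1+N})$. Let
$$Z_R(t)=-\int\chi(r/R)\,\Lambda u\,\partial_tu\,dx.$$
The virial identity and \eqref{ext} give
$$\Big|Z_R'(t)-\int_{r\le R}(\partial_tu)^2dx\Big|\le C\|\vu(t)\|^2_{\HH(R)}.$$
Fix $M\ge4$ and take $R=MT$ with $T$ large. For $|t|\le2T$, the right-hand side is at most $C/(MT)$, by \eqref{decay} and \eqref{small}. Integrate on $[-t,t]$, and average over $t\in[T,2T]$:
$$\int_{-T}^T\int_{r\le MT}(\partial_tu)^2dx\,dt\le\frac1T\int_{T\le|t|\le2T}|Z_R(t)|\,dt+\frac CM.$$
By Cauchy--Schwarz and \eqref{bulk}, applied with $2MT$ in place of $T$, the first term on the right is at most $CM\|\partial_tu\|_{L^2(\{|t|\ge T\}\times\RR^N)}$. This tends to $0$ as $T\to\infty$. Hence $\|\partial_tu\|^2_{L^2(\RR^{1+N})}\le C/M$ for every $M\geq 4$, and $\partial_tu=0$.
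\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We use the following results on a nonzero solution $u$ with the compactness property.
\begin{enumerate}
\item[(a)] It is global \cite[Theorem 1]{DKM16b}.
\item[(b)] It satisfies $E>0$ and $|P|<E$ (\cite{DKM15}; see \cite[Proposition 1.2]{DKM16a}).
\item[(c)] If $\ell=-P/E$, then $u_{-\ell}$ is a solution with the compactness property and zero momentum \cite[Subsection 4.1 and Section 6]{DKM16a}.
\end{enumerate}
Since $(u_{-\ell})_\ell=u$, we may assume $P=0$, and we must show that $u$ is stationary. It is bounded in $\HH$. By Theorem \ref{T:Liouville} and the compactness of $\overline K$, it suffices to prove $\lambda(t)+|x(t)|=o(|t|)$. The arguments are of the type used in \cite{KM08,DKM15}, and we give them for $t\to+\infty$. Note that $0\notin\overline K$, because $E>0$.

\EMPH{Step 1: the scale} Suppose that $t_n\to+\infty$ and $\lambda_n=\lambda(t_n)\ge ct_n$ with $c>0$. Let
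$$u_n(t,x)=\lambda_n^{\frac{N-2}{2}}u\big(t_n+\lambda_nt,\,x(t_n)+\lambda_nx\big).$$
Along a subsequence, $\vu_n(0)$ converges to the data of a nonzero solution $v$, and $-t_n/\lambda_n\to t_*\in\RR$. By continuity of the flow, $\vu_n\to\vec v$ in $\HH$, locally uniformly on the interval of existence of $v$.

Fix $t$ in this interval. Each $\vu_n(t)$ is obtained from an element of $K$ by a scaling and a translation. These parameters stay in a compact set, since otherwise a subsequence would converge weakly to $0$. So $\vec v(t)$ belongs to $\overline K$ up to scaling and translation. Thus $v$ has the compactness property, and it is global by (a).

It follows that $\vu_n(-t_n/\lambda_n)\to\vec v(t_*)\ne0$. But this sequence is obtained from $\vu(0)$ by translations and scalings with $\lambda_n\to\infty$, so it converges weakly to $0$. This contradiction proves $\lambda(t)=o(t)$.

\EMPH{Step 2: the center} By Step 1, the norm of $\vu(t)$ outside the ball $\{|x-x(t)|\le\eps t\}$ tends to $0$ for every $\eps>0$. Together with \eqref{small} and $0\notin\overline K$, this gives $\limsup|x(t)|/t\le1$. Let $e=\frac12|\nabla_{t,x}u|^2-G(u)$ and
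$$X_T(t)=\int x\,\chi\Big(\frac{r}{2T}\Big)e(t,x)\,dx.$$
Then $X_T'=-P+O\big(\|\vu(t)\|^2_{\HH(2T)}\big)$. By \eqref{small}, this tends to $0$ as $T\to\infty$, uniformly for $t\in[0,T]$. Also $X_T(0)=o(T)$ and $X_T(T)=E\,x(T)+o(T)$. Since $E>0$, we get $x(T)=o(T)$.
\end{proof}

\subsection{Self-similar variables}
\label{SS:SS}
In this subsection $u$ is as in Proposition \ref{P:bulk} and $T$ is large. The Lyapunov functional we use is that of \cite{AM01,MZ03}. It was applied to \eqref{CP} in \cite{KM08} and, for large times, in \cite{DKM16b}. Related Morawetz estimates appear in \cite{DJKM17} and, with a shifted vertex, in \cite{ST10}.

In \cite{KM08,DKM16b} the solution is supported in the cone. Here it is not, so we truncate the functional in the region
$$\cC_T=\{t\ge0,\ 2T\le r-t\le3T\}.$$
The next lemma controls the resulting error. It is an $r^{1/2}$-weighted estimate of the kind introduced by Dafermos and Rodnianski \cite{DR10}. Let $L=\partial_t+\partial_r$ and $\uL=\partial_t-\partial_r$.

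\begin{lemma}
\label{L:flux}
There is a constant $C$ such that, for all large $T$,
$$\iint_{\cC_T}\sqrt{\frac rT}\Big((Lu)^2+\frac{u^2}{r^2}\Big)+\sqrt{\frac Tr}\,|\nat u|^2\,dx\,dt\le C.$$
\end{lemma}
\begin{proof}
Let $\psi=r^{\frac{N-1}{2}}u$ and $\mu=\frac{(N-1)(N-3)}{4}\geq 0$. Then
$$\uL L\psi=r^{-2}(\Delta_\omega-\mu)\psi+r^{-\frac{2(N-1)}{N-2}}|\psi|^{p-1}\psi.$$
Multiply by $2r^{1/2}L\psi$, add one quarter of the identity
$$L(r^{-3/2}\psi^2)+\tfrac32r^{-5/2}\psi^2-2r^{-3/2}\psi L\psi=0,$$
and integrate in $\omega$. We obtain $\uL X+LY+W=0$, where
\begin{align*}
X&=\int r^{1/2}(L\psi)^2\,d\omega,\\
Y&=\int r^{-3/2}\Big(|\nabla_\omega\psi|^2+(\mu+\tfrac14)\psi^2-2r^{N+1}G(u)\Big)d\omega,\\
W&=\int\tfrac12r^{-1/2}(L\psi)^2-\tfrac12r^{-3/2}\psi L\psi\\
&\qquad+r^{-5/2}\Big(\tfrac32|\nabla_\omega\psi|^2+\tfrac32(\mu+\tfrac14)\psi^2-\tfrac{3N-2}{N-2}r^{N+1}G(u)\Big)d\omega.
\end{align*}
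The quadratic form $\frac12a^2-\frac12ab+\frac38b^2$ is positive definite. For $r\ge t+T$, the terms with $G$ are absorbed by \eqref{GN} and \eqref{small}. In this region we therefore have
$$Y\ge0,\qquad W\gtrsim\int r^{-5/2}|\nabla_\omega\psi|^2d\omega.$$

Let $\zeta$ be smooth, bounded and nondecreasing, with $\zeta=0$ on $(-\infty,1]$ and $\zeta'=1$ on $[2,3]$. Multiply the identity by $\zeta(\frac{r-t}T)\chi(\frac{r+t}M)$ and integrate over $t,r\ge0$:
$$\iint\frac2T\zeta'\chi X-\frac2M\zeta\chi'Y+\zeta\chi W\,dr\,dt=\int\zeta\chi\,(X+Y)(0,r)\,dr.$$
All three terms on the left are nonnegative. By \eqref{ext} and \eqref{decay}, the right-hand side is at most
$$C\int_{r>T}r^{1/2}\Big(|\nabla_{t,x}u(0)|^2+\frac{u(0)^2}{r^2}\Big)dx\le CT^{-1/2}.$$
Letting $M\to\infty$, we get
$$\iint_{\cC_T}X\,dr\,dt\le CT^{1/2},\qquad\iint_{\cC_T}r^{-1/2}|\nat u|^2dx\,dt\le CT^{-1/2}.$$
Finally, integrate $L(r^{-1/2}\psi^2)=-\frac12r^{-3/2}\psi^2+2r^{-1/2}\psi L\psi$ along the outgoing rays. By Cauchy--Schwarz,
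$$\iint_{\cC_T}r^{-3/2}u^2dx\,dt\lesssim\iint_{\cC_T}X\,dr\,dt+T^{-1/2}\int_{2T\le r\le3T}u(0)^2dx\le CT^{1/2}.$$
Since $r^{N-1}(Lu)^2\lesssim(L\psi)^2+\psi^2/r^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:bulk}]
For $t\ge0$ and $r<t+4T$, set
$$\tau=t+4T,\qquad y=\frac x\tau,\qquad s=\log\tau,\qquad w(s,y)=\tau^{\frac{N-2}2}u(t,x),\qquad\rho=(1-|y|^2)^{-1/2}.$$
Then $\partial_sw=\tau^{\frac{N-2}2}(\tau\partial_tu+\Lambda u)$, and
$$\partial_s^2w=\frac1\rho\Div\big(\rho\nabla w-\rho(y\cdot\nabla w)y\big)-\frac{N(N-2)}4w+|w|^{p-1}w+2y\cdot\nabla\partial_sw+(N-1)\partial_sw.$$
Let
$$\te=\frac12\Big((\partial_sw)^2+|\nabla w|^2-(y\cdot\nabla w)^2\Big)+\frac{N(N-2)}8w^2-G(w).$$
Multiplying the equation by $\rho\,\partial_sw$ and using $\Div(\rho y)=(N-1)\rho+\rho^3$, we find
\begin{equation}
\label{local}
\partial_s(\rho\te)=\Div\Big(\rho\,\partial_sw\big(\nabla w-(y\cdot\nabla w)y\big)+\rho(\partial_sw)^2y\Big)-\rho^3(\partial_sw)^2.
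\end{equation}
Let $\eta=1-\chi\big(\frac{\tau-r}T\big)$ for $r<\tau$, and $\eta=0$ otherwise. Thus $\eta=1$ for $r\le t+2T$ and $\eta=0$ for $r\ge t+3T$. Define $\tE(t)=\int\eta\rho\te\,dy$. In the original variables,
\begin{multline}
\label{tE}
\tE(t)=\int\eta\rho\bigg[\frac12\Big(\partial_tu+\frac{\Lambda u}\tau\Big)^2+\frac12|\nabla u|^2-\frac{(x\cdot\nabla u)^2}{2\tau^2}\\
+\frac{N(N-2)}{8\tau^2}u^2-G(u)\bigg]dx.
\end{multline}

\EMPH{Step 1: almost monotonicity} We show that, for all $t_1>0$,
\begin{equation}
\label{mono}
\tE(t_1)+\int_0^{t_1}\!\!\int\eta\,\frac{(\tau\partial_tu+\Lambda u)^2}{(\tau^2-r^2)^{3/2}}\,dx\,dt\le\tE(0)+\frac CT.
\end{equation}
Multiply \eqref{local} by $\eta$ and integrate. The last term of \eqref{local} gives the double integral in \eqref{mono}. Put $h=1-|y|$, so that $\eta=1-\chi(e^sh/T)$, and let $w_r$ be the radial derivative of $w$. The derivatives of $\eta$ contribute
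$$\iint\frac{e^s}T|\chi'|\,\rho\Big(h\te+(1-|y|^2)w_r\partial_sw+|y|(\partial_sw)^2\Big)dy\,ds$$
to the right-hand side. The expression in parentheses equals
$$\frac{1+|y|}2(\partial_sw+hw_r)^2+h\Big(\frac12|\nat w|^2+\frac{N(N-2)}8w^2-G(w)\Big).$$
Moreover $\partial_sw+hw_r=\tau^{N/2}\big(Lu+\frac{N-2}{2\tau}u\big)$. The integrand is supported in $\cC_T$, where $\tau\approx r$, $h\approx T/r$ and $\rho\approx\sqrt{r/T}$. Drop $-G(w)$ and return to the variables $(t,x)$. The contribution is then at most $C/T$ times the integral in Lemma \ref{L:flux}. This proves \eqref{mono}.

\EMPH{Step 2: behavior at infinity} We show that, for fixed $T$,
\begin{equation}
\label{liminf}
\liminf_{t\to+\infty}\tE(t)\ge E.
\end{equation}
Let $\eps>0$ be small, and split the integral \eqref{tE} into three regions.

On $\{r\ge\tau/2\}$, the bracket is at least $\frac12|\nat u|^2+\frac{N(N-2)}{32r^2}u^2-G(u)$. By \eqref{GN} and \eqref{H}, the integral of this expression over each sphere is nonnegative when $t$ is large. Since $\eta\rho$ is radial, this region contributes a nonnegative amount.

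On $\{\eps t\le r\le\tau/2\}$, $\rho$ is bounded. The contribution tends to $0$ by \eqref{H} and \eqref{ext}.

On $\{r\le\eps t\}$, we have $\eta\rho=1+O(\eps^2)$. By Hardy's inequality and the boundedness of $\vu$, the functions $\Lambda u/\tau$, $x\cdot\nabla u/\tau$ and $u/\tau$ are $O(\eps)$ in $L^2$ of this region. Using \eqref{H} again, the contribution is $E+O(\eps)+o(1)$. This proves \eqref{liminf}.

\EMPH{Step 3: sum of the two time directions} The solution $u(-t)$ satisfies the same assumptions as $u$. Denote its functional by $\tE_-$. In $\tE(0)+\tE_-(0)$, the products $\partial_tu\,\Lambda u$ cancel. At $t=0$ we have $\tau=4T$, $\eta$ is supported in $\{r\le3T\}$, and $|\eta\rho-1|\lesssim\min(1,r^2/T^2)$. Hence
\begin{align*}
\big|\tE(0)+\tE_-(0)-2E\big|&\lesssim\int\min\Big(1,\frac{r^2}{T^2}\Big)\Big(|\nabla_{t,x}u|^2+\frac{u^2}{r^2}+|u|^{p+1}\Big)(0,x)\,dx\\
&\lesssim\frac1{T^2}\int_0^TR\,\|\vu(0)\|^2_{\HH(R)}\,dR\le\frac CT,
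\end{align*}
by \eqref{ext} and \eqref{decay}. Add the inequalities \eqref{mono} for $u$ and for $u(-t)$, let $t_1\to\infty$, and use \eqref{liminf}. Both double integrals are nonnegative, so each of them is at most $C/T$.

\EMPH{Step 4: end of the proof} For $0\le t\le T$ and $r\le T$, we have $\eta=1$ and $\tau\le5T$. Step 3, applied with $T$ and with $2T$, gives
$$\int_0^T\!\!\int_{r\le T}\big((t+4T)\partial_tu+\Lambda u\big)^2+\big((t+8T)\partial_tu+\Lambda u\big)^2dx\,dt\le CT^2.$$
The two expressions being squared differ by $4T\partial_tu$. This bounds $\partial_tu$, and then $\Lambda u$, as required for $t\in[0,T]$. The same argument applied to $u(-t)$ completes the proof of \eqref{bulk}.
\end{proof}

\section{Decay of the initial data}
\label{S:decay}
In this section we prove Proposition \ref{P:decay}. Since $u$ does not radiate, its initial data can be recovered from the values of the nonlinearity outside the light cone. We write this using the translation representation of Lax and Phillips \cite{LP}.

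In odd dimensions, this is the mechanism behind the exterior energy estimate of \cite{DKM12}. That estimate fails in even dimensions \cite{CKS14}, and for $N=4$ we replace it by a Besov estimate. Decay of radial nonradiative solutions in odd dimensions was proved in \cite{DKM21}. See \cite{CL24} for the structure of small nonradial ones.

\subsection{Linear estimates}
Let $D=\sqrt{-\Delta}$. We identify a real pair $(v_0,v_1)\in\HH$ with $\phi=v_1-iDv_0\in L^2(\RR^N,\mathbb C)$. The free wave with these data is
$$(U\phi)(t)=-D^{-1}\im\big(e^{-itD}\phi\big).$$
The solution of $(\partial_t^2-\Delta)v=H$ with data $\phi_0$ corresponds at time $t$ to
$$e^{-itD}\Big(\phi_0+\int_0^te^{it'D}H(t')\,dt'\Big).$$

We say that $\phi$ is \emph{localized in $B_a$} if $(v_0,v_1)$ is supported in $\{r\le a\}$. Since $N\ge3$, the Riesz transforms are bounded on $L^2(r^2dx)$, so that in this case $\|r\phi\|_{L^2}\lesssim a\|\phi\|_{L^2}$. We measure decay with the norms
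$$\|\phi\|_{(R)}=\|\min(1,r/R)\phi\|_{L^2}\approx\inf_{\phi=\phi_1+\phi_2}\|\phi_1\|_{L^2}+R^{-1}\|r\phi_2\|_{L^2}.$$
The Riesz transforms are bounded for these norms, uniformly in $R$.

Let $\cA=(1-\Delta_\omega)^{1/2}$. It commutes with $D$ and with the Fourier transform. Hardy's inequality in Fourier space gives
\begin{equation}
\label{ang}
\|D^{-1}\cA\phi\|_{L^2}\lesssim\|r\phi\|_{L^2}.
\end{equation}

\begin{lemma}
\label{L:Str}
Let $c=\frac5{8p}$ and $0<\kappa<c$. If $\|\phi\|_{(R)}\le MR^{-\kappa}$ for all $R>0$, then
$$\forall R>0,\quad\|U\phi\|_{S(r>R)}\lesssim_\kappa MR^{-\kappa}.$$
\end{lemma}
\begin{proof}
Let $q=2p(1-\frac5{4N})$ and $\sigma=\frac5{4q}$, so that $\frac Nq-\sigma=\frac N{2p}$. For $N=3,4,5$ we have $q=\frac{35}6,\frac{33}8,\frac72$ respectively. In each case $\frac2p+\frac{N-1}q\le\frac{N-1}2$. The Strichartz estimates \cite{KT98}, H\"older's inequality and \eqref{ang} give
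\begin{gather*}
\|D^\sigma U\phi\|_{L^pL^q}\lesssim\|\phi\|_{L^2},\\
\|\cA^\sigma U\phi\|_{L^pL^q}\lesssim\|D^{-\sigma}\cA^\sigma\phi\|_{L^2}\lesssim\|\phi\|_{L^2}^{1-\sigma}\|r\phi\|_{L^2}^\sigma.
\end{gather*}
Define $q_1$ and $q_2$ by $\frac1{q_1}=\frac1q-\frac\sigma{N-1}$ and $q_2=\frac{2p(N-1)}N$. Since $1<\sigma q<N-1$, the Sobolev inequality on the sphere and the trace theorem give, for $a>0$,
$$\|v\|_{L^{q_1}(r=a)}\lesssim a^{-\sigma}\|\cA^\sigma v\|_{L^q(r=a)},\qquad\|v\|_{L^{q_2}(r=a)}\lesssim\|D^\sigma v\|_{L^q(\RR^N)}.$$
We have $\frac q{q_1}+\frac{2p-q}{q_2}=1$. Apply H\"older's inequality on each sphere and integrate over $a>R$:
$$\int_{r>R}|v|^{2p}dx\lesssim R^{-5/4}\|D^\sigma v\|_{L^q}^{2p-q}\|\cA^\sigma v\|_{L^q}^q.$$
Taking $v=U\phi(t)$ and using H\"older's inequality in time, we obtain
$$\|U\phi\|_{S(r>R)}\lesssim R^{-c}\|\phi\|_{L^2}^{1-c}\|r\phi\|_{L^2}^c.$$

Now write $\phi=\sum_{a\in2^{\mathbb Z}}\phi_a$ with $\phi_a=\one_{a/2<r\le a}\phi$. The series converges in $L^2+L^2(r^2dx)\subset L^2+\dot H^{-1}$, and $\|\phi_a\|_{L^2}\lesssim Ma^{-\kappa}$. The last estimate and the usual Strichartz estimate give
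$$\|U\phi_a\|_{S(r>R)}\lesssim\min\big(1,(a/R)^c\big)Ma^{-\kappa}.$$
Summing over $a$ concludes the proof.
\end{proof}

Let $m=1$ if $N=3,4$ and $m=2$ if $N=5$. Let $\alpha=\frac{N-1}2-m$, so that $\alpha=0$ for odd $N$ and $\alpha=\frac12$ for $N=4$. The \emph{profile} of $\phi$ is the real function $g=\PP\phi$ of $(s,\omega)\in\RR\times S^{N-1}$ whose Fourier transform in $s$ is
$$\hat g(\nu,\omega)=(i\nu)^m\hat\phi(\nu\omega)\quad(\nu>0),\qquad\hat g(-\nu,\omega)=\overline{\hat g(\nu,\omega)}.$$
For smooth compactly supported data, the Fourier slice theorem gives
\begin{equation}
\label{Radon}
g(s,\omega)=\partial_s^m\Big(\int_{x\cdot\omega=s}v_1-\partial_s\int_{x\cdot\omega=s}v_0\Big).
\end{equation}
Write $|g|_\beta=\||\nu|^\beta\hat g\|_{L^2(d\nu d\omega)}$. Polar coordinates and Hardy's inequality in Fourier space give
\begin{equation}
\label{iso}
\|\phi\|_{L^2}\approx|g|_\alpha,\qquad\|r\phi\|_{L^2}\approx|sg|_\alpha+|\cA g|_{\alpha-1}.
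\end{equation}
The profile of $e^{-itD}\phi$ is $g(s-t,\omega)$. If $\phi$ is localized in $B_a$, then by \eqref{Radon} we have $g=\partial_sh$ with $h$ supported in $\{|s|\le a\}$.

Let $\Delta_j$ be the dyadic frequency projections, in $x$ or in $s$. The map $\PP$ commutes with them. We set
$$\BB_1=\BB_\infty=L^2\quad(N=3,5),\qquad\BB_1=\dot B^0_{2,1},\quad\BB_\infty=\dot B^0_{2,\infty}\quad(N=4).$$
For $N=4$, the profile of an element of $\BB_\infty$ is defined up to a function of $\omega$, so $\partial_s\PP\phi$ is well defined. If $\phi\in\BB_1$, then $\hat g\in L^1(\RR,L^2(S^3))$, which selects a bounded representative that is continuous in $s$. In all dimensions we can therefore define real-linear operators $\Pi_\pm$ on $\BB_1$ by
$$\PP\Pi_\pm\phi=\one_{\pm s>0}\,\PP\phi.$$

\begin{lemma}
\label{L:cut}
\emph{(i)} The operators $\Pi_\pm$ are bounded from $\BB_1$ to $\BB_\infty$. For $\phi\in\BB_1$, we have $\|\Delta_j\Pi_\pm\phi\|_{L^2}\to0$ as $j\to-\infty$.

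\emph{(ii)} If $\phi\in\BB_1$ is localized in $B_a$ and $0<\kappa\le\frac12$, then
$$\forall R>0,\quad\|\Pi_\pm\phi\|_{(R)}\lesssim_\kappa(a/R)^\kappa\|\phi\|_{L^2}.$$
\end{lemma}
\begin{proof}
We treat $\Pi_+$, and write $\one_+=\one_{s>0}$ and $g=\PP\phi$.

\EMPH{Step 1: proof of \emph{(i)}} For odd $N$ this is immediate. Let $N=4$ and $g_k=\Delta_kg$. We claim that
\begin{equation}
\label{jk}
|\Delta_j(\one_+g_k)|_{1/2}\lesssim\min\big(1,2^{(j-k)/2}\big)|g_k|_{1/2}.
\end{equation}
For $j\le k$, the left-hand side is at most $C2^{j/2}|g_k|_0$, which suffices. For $j>k$, we use $\partial_s(\one_+g_k)=g_k(0)\delta_0+\one_+\partial_sg_k$. It bounds the left-hand side by
$$C\|g_k(0)\|_{L^2_\omega}+C2^{-j/2}|g_k|_1\lesssim|g_k|_{1/2},$$
by Bernstein's inequality. Summing \eqref{jk} over $k$ gives (i).

\EMPH{Step 2: a splitting} By scaling, we assume from now on that $a=1$ and $\|\phi\|_{L^2}=1$. Then $g$ is supported in $\{|s|\le1\}$. By \eqref{iso} and H\"older's inequality,
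\begin{equation}
\label{gk}
|\cA^\theta g|_{\alpha-\theta}\lesssim1,\qquad0\le\theta\le1.
\end{equation}
Let $\mathcal M$ be the multiplier $\min\big(1,\frac{\cA}{R|\nu|}\big)$, defined on each eigenspace of $\cA$. Any $\tilde\phi$ with profile $\tilde g$ satisfies
\begin{equation}
\label{split}
\|\tilde\phi\|_{(R)}\lesssim R^{-1}|s\tilde g|_\alpha+|\mathcal M\tilde g|_\alpha.
\end{equation}
To see this, decompose $\tilde g$ with the multipliers $\chi(R\nu/\cA)$ and $1-\chi(R\nu/\cA)$. Apply the first relation of \eqref{iso} to the first piece, and the second relation to the second piece. The derivative of the cutoff is harmless, because $R^{-1}|\partial_\nu\chi(R\nu/\cA)|\lesssim\mathcal M$.

\EMPH{Step 3: the case $R\ge1$} It suffices to take $\kappa=\frac12$. We apply \eqref{split} to $\tilde g=\one_+g$. By \eqref{gk}, $g$ is bounded in the inhomogeneous space $H^\alpha(\RR,L^2_\omega)$. The function $s\one_+\chi(s)$ is bounded and Lipschitz, so $|s\tilde g|_\alpha\lesssim1$.

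If $N=4$, then by \eqref{gk},
$$|\mathcal M\tilde g|_{1/2}\le R^{-1/2}|\cA^{1/2}\tilde g|_0\le R^{-1/2}|\cA^{1/2}g|_0\lesssim R^{-1/2}.$$

If $N$ is odd, write $g=\partial_sh$ with $h$ compactly supported. Then $|\cA h|_0+|\partial_sh|_0\lesssim1$ by \eqref{gk}, and $\tilde g=\partial_s(\one_+h)-h(0)\delta_0$. Since $\int_\RR\mathcal M^2d\nu=4\cA/R$,
$$|\mathcal M\tilde g|_0^2\lesssim R^{-2}|\cA h|_0^2+R^{-1}\|\cA^{1/2}h(0)\|^2_{L^2_\omega}\lesssim R^{-2}+R^{-1}|\cA h|_0|\partial_sh|_0\lesssim R^{-1}.$$

\EMPH{Step 4: the case $R\le1$} For odd $N$, the estimate follows from (i). Let $N=4$, and write
$$\one_+g=\zeta_1(s/R)g+\tilde g,\qquad\zeta_1=\one_+(1-\chi),\qquad\tilde g=\one_+\chi(s/R)g.$$
Note that $R^{-1}s\tilde g=\zeta_2(s/R)g$, with $\zeta_2=s\one_+\chi$. Both $\zeta_i$ are Lipschitz with compactly supported derivative, so that
$$\int\frac{|\zeta_i(s)-\zeta_i(s')|^2}{|s-s'|^2}ds'\lesssim\frac1{1+|s|}\le|s|^{2\kappa-1}.$$
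We use the double integral form of the $\dot H^{1/2}$ seminorm, Hardy's inequality in $\dot H^{1/2-\kappa}(\RR)$, and scaling. With \eqref{gk}, they give
$$|\zeta_i(s/R)g|_{1/2}\lesssim|g|_{1/2}+R^{-\kappa}|g|_{1/2-\kappa}\lesssim R^{-\kappa}.$$
By \eqref{iso} and \eqref{split}, it remains to bound $|\mathcal M\tilde g|_{1/2}$. Indicator functions of intervals are uniformly bounded multipliers on $\dot H^\beta(\RR)$ for $|\beta|<\frac12$ \cite{Str67}, and $\one_+\chi(s/R)$ is an average of such functions. Hence
$$|\mathcal M\tilde g|_{1/2}\le R^{-\kappa}|\cA^\kappa\tilde g|_{1/2-\kappa}\lesssim R^{-\kappa}|\cA^\kappa g|_{1/2-\kappa}\lesssim R^{-\kappa}.\qedhere$$
\end{proof}

For $N=4$ we also need the following estimate, which is proved in the appendix.

\begin{claim}
\label{C:product}
Let $N=4$. Let $v$ be a solution of \eqref{CP} on an interval $J\ni t_0$, with $M=\|\vec v(t_0)\|_\HH+\|v\|^3_{S(J\times\RR^4)}<\infty$. For any continuous $b:J\to[0,\infty)$ and any $z$,
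$$\big\|\one_{r>b(t)}v^2z\big\|_{L^1(J,\dot B^0_{2,1})}\lesssim M^2\|z\|_{L^\infty(J,\dot B^1_{2,\infty})}.$$
Moreover, if $H\in L^1(\RR,\dot B^0_{2,1})$, the series $\sum_{a\in2^{\mathbb Z}}\one_{a/2<r\le a}H$ converges to $H$ in this space.
\end{claim}

\subsection{Proof of Proposition \ref{P:decay}}
Let $\Omega=\{r>|t|\}$. For a real function $H\in L^1\BB_1$, define
\begin{gather*}
\Phi H=-\Pi_+\int_0^{\infty}e^{itD}H(t)\,dt+\Pi_-\int_{-\infty}^0e^{itD}H(t)\,dt,\\
\Gamma H(t)=U\Big(\Phi H+\int_0^te^{it'D}H(t')\,dt'\Big)(t).
\end{gather*}
Thus $\Gamma H$ solves the wave equation with source $H$ and data $\Phi H$. Let $\mathcal Y=S$ for odd $N$, and $\mathcal Y=L^\infty\dot B^1_{2,\infty}$ for $N=4$. By Lemma \ref{L:cut}(i) and the Strichartz or energy estimates, $\Gamma$ is bounded from $L^1\BB_1$ to $\mathcal Y$.

\EMPH{Step 1: a linear equation with a small potential} Let $\delta>0$ be small. By \eqref{H}, there is $t_1>0$ such that $\|\vu(\pm t_1)\|_{\HH(t_1/2)}\le\delta$. Let $R_0=2t_1$. By \eqref{small}, $u$ coincides on $\Omega\cap\{\pm t\ge0,\ r>R_0\}$ with a global solution of size $O(\delta)$. Set
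$$F=\one_\Omega|u|^{p-1}u,\qquad F_0=\one_{r\le R_0}F,\qquad V=\one_{\Omega\cap\{r>R_0\}}|u|^{p-1}.$$
The function $F_0$ has compact support, and $F\in L^1L^2$. By H\"older's inequality,
\begin{equation}
\label{V1}
\|Vz\|_{L^1L^2(r>R)}\lesssim\delta^{p-1}\|z\|_{S(r>R)},\qquad R\geq 0.
\end{equation}
Using \eqref{V1} for odd $N$ and Claim \ref{C:product} for $N=4$, we obtain
\begin{equation}
\label{V2}
F_0\in L^1\BB_1,\qquad\|Vz\|_{L^1\BB_1}\lesssim\delta^{p-1}\|z\|_{\mathcal Y}.
\end{equation}
The implicit constants depend only on $N$.

Let $v\in\mathcal Y$ solve $(\partial_t^2-\Delta)v=F$ with $\vec v(0)=\vu(0)$. By finite speed of propagation, $v=u$ in $\Omega$. Therefore
\begin{equation}
\label{FV}
F=F_0+Vv\in L^1\BB_1.
\end{equation}

\EMPH{Step 2: recovery of the initial data} Let $\phi(t)$ be the complex function associated with $\vec v(t)$. We show that
\begin{equation}
\label{data}
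\phi(0)=\Phi F,\qquad\text{and hence}\quad v=\Gamma F.
\end{equation}
Let $\phi^+=\int_0^\infty e^{itD}F\,dt$ and $\phi^-=\int_{-\infty}^0e^{itD}F\,dt$. As $t\to\pm\infty$, we have $e^{itD}\phi(t)\to\phi(0)\pm\phi^\pm$ in $L^2$.

By \eqref{H}, $\|\vec v(t)\|_{\HH(|t|)}\to0$. So $\phi(t)$ is the sum of a function localized in $B_{|t|}$ and a remainder that tends to $0$ in $L^2$. After applying $e^{itD}$, the first part has its profile supported in $\{|s+t|\le|t|\}$. This set does not meet $\{\pm s>0\}$ when $\pm t>0$. Passing to the limit,
$$\partial_s\PP\big(\phi(0)\pm\phi^\pm\big)=0\quad\text{on }\{\pm s>0\}.$$

Let $\psi=\phi(0)-\Phi F$. It follows that $\partial_s\PP\psi$ is supported in $\{s=0\}$. Each spherical harmonic coefficient of its Fourier transform is thus a polynomial $\pi(\nu)$. By \eqref{iso},
$$\int_{2^j}^{2^{j+1}}|\pi(\nu)|^2\nu^{2\alpha-2}d\nu\lesssim\sum_{|k-j|\le2}\|\Delta_k\psi\|_{L^2}^2.$$
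By Lemma \ref{L:cut}(i), the right-hand side is bounded and tends to $0$ as $j\to-\infty$. Recall that $2\alpha-2\in\{-2,-1\}$. Boundedness as $j\to+\infty$ shows that $\pi$ is constant. The limit as $j\to-\infty$ shows that this constant is $0$. Hence $\psi=0$.

\EMPH{Step 3: a first decay estimate} Let $\gamma=\frac9{16p}$, so that $\gamma<c<\frac12$. For $H\in L^1\BB_1$ vanishing outside $\Omega$, let
$$[H]=\sup_{R>0}R^\gamma\|H\|_{L^1L^2(r>R)},\qquad H_a=\one_{a/2<r\le a}H.$$
The function $H_a$ is supported in $\{r\le a,\ |t|\le a\}$. By finite speed of propagation, $e^{itD}H_a(t)$ is localized in $B_{2a}$ for every $t$. Lemma \ref{L:cut}(ii) gives
\begin{equation}
\label{PhiH}
\|\Phi H_a\|_{(R)}\lesssim_\kappa(a/R)^\kappa\|H_a\|_{L^1L^2},\qquad0<\kappa\le\tfrac12.
\end{equation}
We also have $\|e^{itD}H_a(t)\|_{(R)}\lesssim\min(1,a/R)\|H_a(t)\|_{L^2}$. Apply Lemma \ref{L:Str}, with Minkowski's inequality for the Duhamel term:
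$$\|\Gamma H_a\|_{S(r>R)}\lesssim_\kappa(a/R)^\kappa\|H_a\|_{L^1L^2},\qquad0<\kappa<c.$$
The series $\sum H_a$ converges to $H$ in $L^1\BB_1$, so $\Gamma H=\sum\Gamma H_a$. Choose $\kappa\in(\gamma,c)$ for $a\le R$ and $\kappa\in(0,\gamma)$ for $a>R$. Summing over $a$,
\begin{equation}
\label{GammaH}
\|\Gamma H\|_{S(r>R)}\lesssim R^{-\gamma}[H].
\end{equation}

Let $\mathcal TH=V\,\Gamma H$. By \eqref{V1}, \eqref{V2} and \eqref{GammaH}, we can fix $\delta$ so small that
$$\|\mathcal TH\|_{L^1\BB_1}\le\tfrac12\|H\|_{L^1\BB_1},\qquad[\mathcal TH]\le\tfrac12[H].$$
By \eqref{FV} and \eqref{data}, $F=F_0+\mathcal TF$. Hence $F=\sum_{n\ge0}\mathcal T^nF_0$, with convergence in $L^1\BB_1\subset L^1L^2$. It follows that $[F]\le2[F_0]$, which is finite because $F_0$ has compact support. By \eqref{GammaH},
$$\|u\|_{S(\Omega\cap\{r>R\})}\le\|\Gamma F\|_{S(r>R)}\le CR^{-\gamma}.$$

\EMPH{Step 4: end of the proof} Since $p\gamma=\frac9{16}$, Step 3 gives $\|F_a\|_{L^1L^2}\le C\min(1,a^{-9/16})$. By \eqref{data} and \eqref{PhiH} with $\kappa=\frac12$,
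$$\|\phi(0)\|_{(R)}\lesssim R^{-1/2}\sum_{a\in2^{\mathbb Z}}a^{1/2}\|F_a\|_{L^1L^2}\le CR^{-1/2}.$$
Finally, $\partial_tu(0)=\re\phi(0)$ and $\nabla u(0)=-\nabla D^{-1}\im\phi(0)$. The Riesz transforms are bounded for $\|\cdot\|_{(R)}$, so \eqref{decay} follows.\qed

\appendix
\section{Proof of Claim \ref{C:product}}
The indicator function of a ball $B\subset\RR^4$ is a bounded multiplier on $\dot H^{\pm1/4}$ (see \cite{Str67}). By scaling, its norm does not depend on the radius. Hence
$$\|\Delta_j(\one_B\Delta_kh)\|_{L^2}\lesssim2^{-|j-k|/4}\|\Delta_kh\|_{L^2}.$$
So these multipliers are uniformly bounded on $\dot B^0_{2,1}$. The same estimate gives the last assertion of the claim, by dominated convergence. It remains to bound $v^2z$.

Write $v_k=\Delta_kv$ and $z_k=\Delta_kz$, and normalize $\|z\|_{L^\infty\dot B^1_{2,\infty}}=1$. Let $c_k=2^{k/6}\|v_k\|_{L^2L^6}$. The endpoint Strichartz estimate \cite{KT98} and Minkowski's inequality give $\sum c_k^2\lesssim M^2$. By Bernstein's inequality,
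$$\|v_k\|_{L^2L^q}\lesssim2^{k(\frac12-\frac4q)}c_k\quad(q\ge6),\qquad\|z_k\|_{L^\infty L^q}\lesssim2^{k(1-\frac4q)}\quad(q\ge2).$$
Let $\eps_1,\eps_2,\eps_3\in[-\frac16,\frac16]$ with $\eps_0=\eps_1+\eps_2+\eps_3\ge0$. Use H\"older's inequality with $\frac4{q_1}=\frac12+\eps_1$, $\frac4{q_2}=\frac12+\eps_2$ and $\frac4{q_3}=1+\eps_3$, and then Bernstein's inequality for $\Delta_j$:
$$\|\Delta_j(v_{k_1}v_{k_2}z_{k_3})\|_{L^1L^2}\lesssim2^{\eps_0j-\eps_1k_1-\eps_2k_2-\eps_3k_3}c_{k_1}c_{k_2}.$$
The left-hand side vanishes unless $j\le\max k_i+C$. Take $\eps_i=\frac16$ for a largest $k_i$. If $j\le\min k_i$, set the other two exponents equal to $0$. Otherwise, take $-\frac16$ for a smallest $k_i$ and $0$ for the remaining one.

In both cases the bound is $C2^{-d/6}c_{k_1}c_{k_2}$, where $d$ is the diameter of $\{j,k_1,k_2,k_3\}$. Since $3d\ge|k_1-k_2|+|j-k_1|+|k_3-k_1|$, we conclude that
$$\|v^2z\|_{L^1\dot B^0_{2,1}}\lesssim\sum_{k_1,k_2}2^{-|k_1-k_2|/18}c_{k_1}c_{k_2}\lesssim M^2.$$
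This proves the claim.\qed

\end{document}
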